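\documentclass[10pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=32mm]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{assumption}[theorem]{Assumption}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\E}{\mathbb E}
\renewcommand{\P}{\mathbb P}
\newcommand{\ii}{\mathrm i}
\newcommand{\dd}{\mathrm d}
\newcommand{\T}{\mathsf T}
\newcommand{\X}{\mathcal X}
\newcommand{\I}{\mathcal I}
\newcommand{\cR}{\mathcal R}
\newcommand{\cD}{\mathcal D}
\newcommand{\cE}{\mathcal E}
\newcommand{\eM}{\eta_{\mathrm M}}
\newcommand{\Ac}{\mathring A}
\newcommand{\av}[1]{\langle #1\rangle}
\DeclareMathOperator{\tr}{tr}
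\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\col}{col}
\DeclareMathOperator{\row}{row}
\DeclareMathOperator{\sq}{sq}

\begin{document}

\title[Universality for the Littlewood--Richardson rule]{Local Law and Bulk Universality for the Littlewood--Richardson Rule}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The tensor product of two irreducible representations of $U(N)$ defines a random highest weight $\nu$, the quantized counterpart of the spectrum of $A+UBU^*$. We prove that, around every site of the bulk, the particles $\nu_i-i+1$ converge to the discrete sine process. We also prove a local law, governed by the free additive convolution, which determines their counting function up to $N^\epsilon$ particles. The two highest weights are only required to be of order $N$ and to have non-degenerate limit shapes. The local law and the sine process are also obtained for representations of the symmetric group induced from $S_{n_1}\times S_{n_2}$.
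\end{abstract}

\maketitle

{\footnotesize
\noindent\textit{Keywords}: Free convolution, subordination, tensor products, discrete sine process

\noindent\textit{AMS Subject Classification (2020)}: 46L54, 60B20, 22E46, 20C30\par}

\section{Introduction}

The free additive convolution describes the limit of two addition problems. The first asks for the spectrum of $A+UBU^*$, with $U$ a Haar unitary \cite{Voi}. The second asks for the decomposition $V_\alpha\otimes V_\beta=\bigoplus_\nu c^\nu_{\alpha\beta}V_\nu$ of a product of irreducible representations of $U(N)$. Here $c^\nu_{\alpha\beta}$ are the Littlewood--Richardson coefficients, and a component is sampled with probability
\begin{equation}\label{LR}
\P(\nu)=\frac{c^\nu_{\alpha\beta}\dim V_\nu}{\dim V_\alpha\,\dim V_\beta}\,.
\end{equation}
The second problem turns into the first when the highest weights are dilated at fixed $N$. We consider instead highest weights of order $N$. The particles $\nu_i-i+1$ then fill a positive fraction of the lattice, and their discreteness survives in the limit.

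In this paper we determine the local behavior of \eqref{LR} in the bulk. Theorem~\ref{thm:local} is a local law that holds down to $N^\epsilon$ lattice spacings. Our main result, Theorem~\ref{thm:sine}, states that the particles near any given site converge to the discrete sine process. Theorem~\ref{thm:sym} gives both statements for induced representations of symmetric groups.

For random matrices the corresponding questions have been answered. After Kargin's work \cite{Kar}, Bao, Erd\H os and Schnelli \cite{BES} proved that the subordination equations are stable in the bulk and deduced a local law on the scale $N^{-2/3}$. They reached the optimal scale and precision in \cite{BES2,BES3}. Che and Landon \cite{CL} then proved bulk universality, and Ji and Park \cite{JP} edge universality.

For representations, the general results are macroscopic. The connection with free convolution is due to Biane, for unitary groups with large weights \cite{Bi95} and for symmetric groups \cite{Bi98}. In our regime, Bufetov and Gorin proved a law of large numbers \cite{BG15} and a central limit theorem \cite{BG18}; see also \cite{CNS,Sn}. Local limits are known when additional structure is available. The discrete sine process was found for the Plancherel measure in \cite{BOO,Jo}, and for non-colliding walks, which correspond to repeated tensoring with exterior powers, in \cite{GP}. Gorin \cite{Go} obtained it for general tensor products after a further restriction to a smaller unitary group, a step that supplies a determinantal formula. Ahn \cite{Ahn} obtained the Airy process at the edge for products of many factors. The measure \eqref{LR} itself has no known determinantal structure, and we know of no earlier local law or bulk limit for it with general $\alpha$ and $\beta$.

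Our proof has three parts. First, we realize the particles as the spectrum of a sum $A+B$ of matrices with non-commuting entries, as in \cite{Bi95,CNS}. Commutators replace the integration by parts of Pastur and Vasilchuk \cite{PV} and give exact perturbed subordination equations, to which the stability theorem of \cite{BES} applies. The unknowns are now operators, and their errors are small only outside subspaces of small dimension. We therefore run the continuity argument on ranks.

Second, we show that functions of $A$ act almost as scalars on nearby eigenspaces of $A+B$. From this we deduce that \eqref{LR} approximately satisfies the detailed balance relation of a discrete logarithmic gas. That relation is the one behind the discrete loop equations of \cite{BGG}. The overall plan of combining an eigenvector estimate with loop equations parallels \cite{BH,GHW} for continuous spectra.

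Third, we identify the limit by a variational argument. The square root of the law of the particles in a window is a wave function of lattice fermions. Detailed balance expresses its kinetic energy through the Green function, and the local law shows that this energy is within $o(1)$ of the minimum. The wave function must then be locally the Fermi sea, whose particles form the discrete sine process. The link between logarithmic gases and free fermion ground states is classical; see \cite{Sp}.

\subsection{Notation}
The letters $c$ and $C$ stand for positive constants that are independent of the large parameter $\ell$ introduced below. We write $a\lesssim b$ for $a\le Cb$, and $\|\cdot\|$ for the operator norm. The spectral parameter is $z=E+\ii\eta$. For an interval $\I$ we set $\mathcal S_\I(a,b)=\{z:\ E\in\I,\ a\le\eta\le b\}$.

\section{Main results}

\subsection{Free additive convolution}
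The Stieltjes transform of a measure $\mu$ is $m_\mu(z)=\int(t-z)^{-1}\dd\mu(t)$. Let $\mu_\alpha,\mu_\beta$ be probability measures with Stieltjes transforms $m_\alpha,m_\beta$, and let $m_0$ be the Stieltjes transform of $\mu_\alpha\boxplus\mu_\beta$. By \cite{BB,CG} there are unique holomorphic functions $\omega_\alpha,\omega_\beta$ on $\C^+$, with imaginary parts at least $\im z$ and asymptotic to $z$ as $z\to\ii\infty$, such that
\begin{equation}\label{sub}
m_\alpha(\omega_\alpha(z))=m_\beta(\omega_\beta(z))=m_0(z)\,,\qquad \omega_\alpha(z)+\omega_\beta(z)-z=-\frac1{m_0(z)}\,.
\end{equation}

\begin{assumption}\label{ass}
The measures $\mu_\alpha,\mu_\beta$ depend on a parameter $\ell\to\infty$, are supported in a fixed interval $[-C_0,C_0]$, and converge weakly to $\mu_1,\mu_2$. Neither limit is a point mass, and the support of at least one of them contains three or more points.
\end{assumption}

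Let $\mathcal B$ be the \emph{regular bulk} of $\mu_1\boxplus\mu_2$ \cite[Definition 2.4]{BES}. This is the non-empty open set on which that measure has a continuous, finite and positive density. We abbreviate $m_\alpha'=m_\alpha'(\omega_\alpha(z))$ and $m_\beta'=m_\beta'(\omega_\beta(z))$. The next statement collects Theorems 2.5 and 2.7, Lemma 5.1 and Corollary 5.2 of \cite{BES}.

\begin{proposition}\label{prop:stab}
Let Assumption~\ref{ass} hold, let $\I\subset\mathcal B$ be a compact interval and let $\eM<\infty$. There is $k\in(0,1]$ such that for large $\ell$, on $\mathcal S_\I(0,\eM)$ and for $\omega\in\{\omega_\alpha,\omega_\beta\}$,
\begin{equation}\label{stab}
\im\omega\ge k\,,\qquad |\omega|+|\omega'|\le k^{-1}\,,\qquad \Big|m_\alpha'+m_\beta'-\frac{m_\alpha'm_\beta'}{m_0^2}\Big|\ge k\,.
\end{equation}
Moreover, $m_0\to m_{\mu_1\boxplus\mu_2}$ uniformly on this domain.
\end{proposition}

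The last expression in \eqref{stab} is $m_0^2$ times the Jacobian determinant studied in \cite{BES}. On the same domain, \eqref{sub} and \eqref{stab} give
\begin{equation}\label{stab2}
c\le\im m_0\le|m_0|\le C\,,\qquad c\le\max\{|m_\alpha'|,|m_\beta'|\}\le C\,.
\end{equation}

\subsection{Highest weights as measures}
Let $N$ be an integer with $\ell\le N\le\ell^{10}$, and put $\kappa=\ell/N$. The principal case is $\ell=N$, $\kappa=1$. Larger values of $N$ will be used for symmetric groups.

A \emph{signature} is a sequence of integers $\nu_1\ge\dots\ge\nu_N$. Its particles are $x_i=\nu_i-i+1$, and we write $\X=\X(\nu)=\{x_1,\dots,x_N\}$. For $x\in\Z$ define
\begin{equation}\label{weights}
w_x^+=\kappa\,\mathbf 1(x\in\X)\prod_{y\in\X\setminus\{x\}}\frac{x+1-y}{x-y}\,,\qquad
w_x^-=\frac{\mathbf 1(x+1\in\X)}{\kappa}\prod_{y\in\X\setminus\{x+1\}}\frac{x-y}{x+1-y}\,.
\end{equation}
By Weyl's formula, a jump of a particle from $x$ to $x+1$ multiplies $\dim V_\nu$ by $w_x^+/\kappa$, and a jump from $x+1$ to $x$ multiplies it by $\kappa w_x^-$. Each weight is positive if the jump is possible and zero otherwise. The \emph{Perelomov--Popov measure} of $\nu$ is the probability measure
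$$\mu_\nu=\frac1\ell\sum_x w_x^+\,\delta_{x/\ell}\,;$$
see \cite{BG15}. Let $m_\nu$ be its Stieltjes transform. Partial fractions give
\begin{equation}\label{Theta}
\Theta(z):=\kappa-m_\nu(z)=\kappa\prod_{y\in\X}\frac{\ell z+1-y}{\ell z-y}\,,\qquad
\frac1{\Theta(z)}=\frac1\kappa+\sum_x\frac{w_x^-}{x-\ell z}\,.
\end{equation}
In particular,
\begin{equation}\label{logTheta}
\log\frac{\Theta(z)}\kappa=\int_{\mathcal U}\frac{\dd t}{\ell z-t}\,,\qquad \mathcal U=\bigcup_{y\in\X}[y-1,y]\,.
\end{equation}

From now on $\alpha,\beta$ are signatures, $\mu_\alpha,\mu_\beta$ are their Perelomov--Popov measures, and $\nu$ has the law \eqref{LR}. In view of \eqref{logTheta}, the predicted density of particles is
\begin{equation}\label{rho}
\varrho(E)=-\frac1\pi\arg\Theta_0(E+\ii0)\in[0,1]\,,\qquad \Theta_0=\kappa-m_0\,.
\end{equation}
By \eqref{stab2}, it stays away from $0$ and $1$ on compact subsets of $\mathcal B$.

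For $\ell=N$, the function $\varrho$ is, up to a shift, the density of the quantized free convolution of \cite{BG15}. In this case Assumption~\ref{ass} asks that the entries of $\alpha$ and $\beta$ be $O(N)$ and that the profiles $i/N\mapsto\alpha_i/N$ and $i/N\mapsto\beta_i/N$ converge. Neither limit may be constant, and at least one must take more than two values.

\subsection{Local law and universality}

\begin{theorem}\label{thm:local}
Let Assumption~\ref{ass} hold, let $\I\subset\mathcal B$ be a compact interval, and fix $\gamma,\eM>0$. For all $\epsilon,D>0$ and large $\ell$, with probability at least $1-\ell^{-D}$,
\begin{equation}\label{locallaw}
|m_\nu(z)-m_0(z)|\le\frac{\ell^\epsilon}{\ell\eta}\qquad\text{for all }z\in\mathcal S_\I(\ell^{-1+\gamma},\eM)\,.
\end{equation}
\end{theorem}

\begin{corollary}\label{cor:rig}
In the same setting, with probability at least $1-\ell^{-D}$,
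$$\Big|\#\{i:\ x_i>\ell E\}-\ell\int_E^\infty\varrho(t)\,\dd t\Big|\le\ell^\epsilon\qquad\text{for all }E\in\I\,.$$
\end{corollary}

The \emph{discrete sine process} of density $\rho\in(0,1)$ is the determinantal process on $\Z$ with kernel
$$\mathsf K_\rho(x,y)=\frac{\sin\pi\rho(x-y)}{\pi(x-y)}\,,\qquad \mathsf K_\rho(x,x)=\rho\,.$$

\begin{theorem}\label{thm:sine}
Let Assumption~\ref{ass} hold and let $\I\subset\mathcal B$ be a compact interval. For any fixed distinct integers $y_1,\dots,y_p$, as $\ell\to\infty$,
$$\max_{x_0\in\ell\I\cap\Z}\Big|\P\big(x_0+y_1,\dots,x_0+y_p\in\X(\nu)\big)-\det\big[\mathsf K_{\varrho(x_0/\ell)}(y_i,y_j)\big]_{i,j=1}^p\Big|\longrightarrow0\,.$$
\end{theorem}

\begin{remark}
No average over $x_0$ is taken, and no regularity of $\alpha$ or $\beta$ on small scales is assumed. We do not treat the edges, or the case in which both limit measures have two atoms.
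\end{remark}

\subsection{Applications}
The first application is to longer products.

\begin{corollary}\label{cor:many}
Let $\ell=N$ and fix $j\ge3$. Suppose that the measures $\mu_{\alpha^{(1)}},\dots,\mu_{\alpha^{(j)}}$ are supported in $[-C_0,C_0]$ and converge to limits $\mu_1,\dots,\mu_j$, none of them a point mass. Sample a component $V_\nu$ of $V_{\alpha^{(1)}}\otimes\dots\otimes V_{\alpha^{(j)}}$ with probability proportional to its multiplicity times its dimension. If $x_0/N$ converges to a point $E$ in the regular bulk of $\mu=\mu_1\boxplus\dots\boxplus\mu_j$, then $\X(\nu)-x_0$ converges to the discrete sine process of density $-\pi^{-1}\arg(1-m_\mu(E+\ii0))$.
\end{corollary}

The second application is to symmetric groups. Let $n=n_1+n_2$ and $\ell=\sqrt n$. For a Young diagram $\nu$, let $f^\nu$ be the dimension of the corresponding irreducible representation, and let $c(\square)$ be the content of a box. The rescaled \emph{transition measure} \cite{Ke} is
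$$\widetilde\mu_\nu=\sum_{\square}\frac{f^{\nu+\square}}{(|\nu|+1)f^\nu}\,\delta_{c(\square)/\ell}\,,$$
where the sum runs over the boxes that can be added to $\nu$. Given diagrams $\alpha,\beta$ with $n_1,n_2$ boxes, induction from $S_{n_1}\times S_{n_2}$ to $S_n$ defines the law
\begin{equation}\label{LRS}
\widetilde\P(\nu)=\binom n{n_1}^{-1}\frac{c^\nu_{\alpha\beta}f^\nu}{f^\alpha f^\beta}\,.
\end{equation}

\begin{theorem}\label{thm:sym}
Suppose that $\widetilde\mu_\alpha,\widetilde\mu_\beta$ satisfy Assumption~\ref{ass}, and let $\nu$ have the law \eqref{LRS}.
\begin{itemize}
\item[$(i)$] Theorem~\ref{thm:local} holds for the Stieltjes transforms of $\widetilde\mu_\nu$ and $\widetilde\mu_\alpha\boxplus\widetilde\mu_\beta$.
\item[$(ii)$] If $x_0/\sqrt n\to E\in\mathcal B$, then $\{\nu_i-i+1-x_0:\ i\ge1\}$ converges to the discrete sine process of density $1-\pi^{-1}\arg m_{\mu_1\boxplus\mu_2}(E+\ii0)$.
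\end{itemize}
\end{theorem}

For a semicircular limit, the density in $(ii)$ is $\pi^{-1}\arccos(E/2)$, as for the Plancherel measure \cite{BOO}.

\subsection{Organization of the paper}
Section~\ref{s:alg} introduces the matrix model and its exact identities. Theorem~\ref{thm:local} and Corollary~\ref{cor:rig} are proved in Section~\ref{s:local}. Section~\ref{s:db} derives detailed balance, and Section~\ref{s:sine} uses it to prove Theorem~\ref{thm:sine}. The applications are proved in Section~\ref{s:app}.

\section{The quantized matrix model}\label{s:alg}

\subsection{Definitions}
Let $V=V_\alpha\otimes V_\beta$, with an invariant inner product. We regard an operator $M$ on $\C^N\otimes V$ as an $N\times N$ matrix with entries $M_{ab}\in\mathrm{End}(V)$, and we identify $W\in\mathrm{End}(V)$ with $1\otimes W$. Put
$$\tr M=\frac1N\sum_aM_{aa}\in\mathrm{End}(V)\,,\qquad (M^\T)_{ab}=M_{ba}\,.$$
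The partial trace $\tr$ is not cyclic, and $\T$ does not reverse products, but both commute with taking adjoints. The full normalized trace, on either space, is denoted by $\av{\cdot}$. It is cyclic, and $\av{\tr M}=\av M$.

We also put
$$\col(M)=\tr M^*M\,,\qquad \row(M)=\tr MM^*\,,\qquad \sq(M)=\col(M)+\row(M)\,.$$
None of these changes when $M$ is replaced by $M^\T$. For $u,v\in V$, the Cauchy--Schwarz inequality gives
\begin{equation}\label{CS}
|(u,\tr(M_1M_2)v)|^2\le(u,\row(M_1)u)\,(v,\col(M_2)v)\,.
\end{equation}

Let $\mathsf E^\alpha_{ab}$ and $\mathsf E^\beta_{ab}$ be the actions of the matrix units of $\mathfrak{gl}_N$ on the two factors of $V$. Define Hermitian matrices and the Green function by
$$A_{ab}=\ell^{-1}\mathsf E^\alpha_{ba}\,,\qquad B_{ab}=\ell^{-1}\mathsf E^\beta_{ba}\,,\qquad H=A+B\,,\qquad G=G(z)=(H-z)^{-1}\,.$$
Every entry of $A$ commutes with every entry of $B$. We write
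$$h(M)=\tr(GM)\,,\qquad m=\tr G\,.$$

Let $P_\nu$ be the projection of $V$ onto its $\nu$-isotypic component $V^{(\nu)}$, so that $\av{P_\nu}=\P(\nu)$. We identify a function $\Phi(\nu)$ with the operator $\sum_\nu\Phi(\nu)P_\nu$. Then $\av\Phi=\E\Phi$.

An operator on $V$ or on $\C^N\otimes V$ is called \emph{invariant} if it commutes with the diagonal action of $U(N)$. The matrices $A$ and $B$ are invariant, and $\tr$ preserves invariance. An invariant operator on $V$ commutes with the $P_\nu$ and with the entries of $H$ and $G$. For a matrix $M$, invariance means
\begin{equation}\label{inv}
[H_{ab},M_{cd}]=\ell^{-1}(\delta_{ad}M_{cb}-\delta_{cb}M_{ad})\,.
\end{equation}

\begin{lemma}\label{lem:basic}
Let $\Pi_x$ be the spectral projection of $\ell H$ at $x$.
\begin{itemize}
\item[$(i)$] On the summand $V_{\nu+e_i}$ of $\C^N\otimes V_\nu$, the matrix $\ell H$ acts as $x_i(\nu)$. Moreover, $\ell\tr\Pi_x=w_x^+$ and $m=m_\nu$.
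\item[$(ii)$] If $M$ is invariant and $g$ is any function, then $\tr(g(H)M)=\tr(Mg(H))$. The norm of this operator on $V^{(\nu)}$ is at most $\|M\|$ times the value of $\tr|g(H)|$ at $\nu$.
\end{itemize}
\end{lemma}

\begin{proof}
By Pieri's rule, $\C^N\otimes V_\nu$ is the sum of those $V_{\nu+e_i}$ for which $\nu+e_i$ is a signature. The matrix $2\ell H$ is the quadratic Casimir operator of the product minus those of the two factors. On $V_\nu$ the Casimir operator equals $\sum_i\nu_i(\nu_i+N+1-2i)$, which gives the eigenvalue $x_i$. By Schur's lemma, $\tr\Pi_{x_i}$ acts on $V_\nu$ as $\dim V_{\nu+e_i}/(N\dim V_\nu)$. This proves $(i)$.

Contracting \eqref{inv} gives $\tr[H,M]=0$ for every invariant $M$. Iterating gives the first claim of $(ii)$. For the second, write $g=g_1g_2$ with $|g_1|=|g_2|$ and apply \eqref{CS} to $\tr(g_2(H)\cdot Mg_1(H))$.
\end{proof}

Applying $(i)$ to a single factor shows that $\|A\|,\|B\|\le C_0$, and that $\tr y(A)$ is the scalar $\int y\,\dd\mu_\alpha$.

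\subsection{Exact identities}
Let $M$ be invariant and $z$ non-real. Since $[M_{ab},\,\cdot\,]$ is a derivation, \eqref{inv} gives
\begin{equation}\label{comm}
[M_{ab},G_{cd}]=\ell^{-1}\big(G_{cb}(MG)_{ad}-(GM)_{cb}G_{ad}\big)\,.
\end{equation}
Setting $c=b$ and summing, we get
\begin{equation}\label{contr}
\kappa\sum_b[M_{ab},G_{bd}]=m\,(MG)_{ad}-h(M)\,G_{ad}\,.
\end{equation}

\begin{lemma}\label{lem:transp}
Let $M$ be invariant and let $Y$ be a function of $A$. Then
\begin{align}
\kappa G^\T&=\Theta\,(H^\T-\kappa^{-1}-z)^{-1}\,,\label{T1}\\
(GM)^\T&=(\kappa M^\T-h(M))\,\Theta^{-1}G^\T\,,\label{T2}\\
(BGY)^\T&=\Theta^{-1}\big(\kappa(GY)^\T B^\T-h(B)(GY)^\T\big)\,.\label{T3}
\end{align}
\end{lemma}

\begin{proof}
Equation \eqref{contr} can be rewritten as $\Theta(MG)^\T=\kappa G^\T M^\T-h(M)G^\T$. The choice $M=H-z$ gives \eqref{T1}. Replacing $(M,z)$ by $(M^*,\bar z)$ and taking adjoints gives \eqref{T2}. For \eqref{T3}, take $M=B$ in \eqref{contr}, multiply by $Y$ on the right, and use that the entries of $B$ and $Y$ commute.
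\end{proof}

Identity \eqref{T1} is a form of the quantum Liouville formula; see \cite{Mo}.

We call $Y=y(A)$ \emph{admissible} if $y$ is holomorphic and bounded by a constant in the complex $k/2$-neighborhood of $[-C_0,C_0]$. Admissible matrices are closed under products and adjoints. They include fixed polynomials in $A$ and, by \eqref{stab}, the matrix
$$G_\alpha=G_\alpha(z)=(A-\omega_\alpha(z))^{-1}\,.$$
The same terminology applies to functions of $B$.

\begin{lemma}\label{lem:adm}
If $Y$ is admissible, then $\kappa\|Y^\T\|\le C$.
\end{lemma}

\begin{proof}
By Cauchy's formula it suffices to treat $Y=(A-\zeta)^{-1}$, with $\zeta$ non-real and at distance $k/4$ from $[-C_0,C_0]$. Apply \eqref{T1} to the single factor $V_\alpha$. It shows that $\kappa Y^\T$ acts as $(\kappa-m_\alpha(\zeta))/(s-\zeta)$ on the eigenspace of the Hermitian matrix $A^\T-\kappa^{-1}$ with eigenvalue $s$. This is bounded if $|s-\zeta|\ge k/8$. Otherwise $s$ is at distance at least $k/8$ from $[-C_0,C_0]$. Then $Y^\T$ has no pole at $\zeta=s$, so $m_\alpha(s)=\kappa$, and our expression is a bounded difference quotient of $m_\alpha$.
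\end{proof}

The failure of cyclicity is measured by
$$\cD(Y)=\tr[A,GY]=-\tr[B,GY]\,.$$
It satisfies $\av{\cD(Y)}=0$ and will play the role of a divergence.

\begin{lemma}\label{lem:SD}
For every function $Y$ of $A$,
\begin{align}
\tr(BGY)&=\tr Y-h((A-z)Y)-\cD(Y)\,,\label{BGY}\\
\cR_\alpha(Y):=\Theta\,\cD(Y)&=h(B)h(Y)+m\,h((A-z)Y)-m\tr Y\,.\label{SD}
\end{align}
\end{lemma}

\begin{proof}
We have $\tr(BGY)=\tr(GYB)-\cD(Y)$. Substituting $B=(H-z)-(A-z)$ in $\tr(GYB)$ and using Lemma~\ref{lem:basic}$(ii)$ gives \eqref{BGY}. Since the entries of $B$ and $Y$ commute, \eqref{contr} gives $-\kappa\cD(Y)=m\tr(BGY)-h(B)h(Y)$. Inserting \eqref{BGY} gives \eqref{SD}.
\end{proof}

\section{Proof of Theorem~\ref{thm:local}}\label{s:local}

\subsection{Outline of proof}
We first show that $\cR_\alpha(Y)$ is small, assuming rough bounds on $G$. We then solve \eqref{SD} by a continuity argument in $\eta$, which also reproduces the rough bounds. We use an operator version of the stochastic domination of \cite{EKY}. Let $\|T\|_p=\av{|T|^p}^{1/p}$.

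\begin{definition}
Let $T$ be an operator with $\|T\|\le\ell^C$ and let $\Psi\ge\ell^{-C}$ be a number, both depending on $\ell$ and possibly on other parameters. We write $T\prec\Psi$ if, for all $p$ and $\epsilon>0$, we have $\|T\|_p\le\ell^\epsilon\Psi$ for large $\ell$, uniformly in the parameters.
\end{definition}

Equivalently, for all $\epsilon,D>0$ and large $\ell$, at most a fraction $\ell^{-D}$ of the singular values of $T$ exceed $\ell^\epsilon\Psi$. For functions of $\nu$ this is the usual notion. All operators below have polynomially bounded norms, since $N\le\ell^{10}$ and $\eta\ge1/\ell$.

By H\"older's inequality, $\prec$ respects sums and products. If $M\prec\Psi$, then $M$ is the sum of an operator of norm at most $\ell^\epsilon\Psi$ and an operator whose $p$-norms are all $O(\ell^{-D})$. Hence
\begin{equation}\label{rule}
\col(Z)\prec\Xi\ \Rightarrow\ \col(MZ)\prec\Psi^2\Xi\,,\qquad \row(Z)\prec\Xi\ \Rightarrow\ \row(ZM)\prec\Psi^2\Xi\,.
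\end{equation}
For $W\in\mathrm{End}(V)$ we also have $\col(ZW)=W^*\col(Z)W$ and $\row(WZ)=W\row(Z)W^*$. Thus multiplying $Z$ on either side by such a $W\prec\Psi$ costs a factor $\Psi^2$ in the bound on $\sq(Z)$.

\subsection{Concentration estimate}

\begin{proposition}\label{prop:conc}
Let $|z|\le C$, $\eta\ge1/\ell$ and $1\le K\le\ell$. If $\tr|G|\prec K$ and $\Theta^{-1}\prec K$, then for admissible $Y$
$$\cR_\alpha(Y)\prec\frac{K^{C}}{\ell\eta}\,,$$
with a universal exponent $C$.
\end{proposition}

\begin{proof}
By Lemma~\ref{lem:basic}, $h(M)\prec K$ for bounded invariant $M$. Also $\col(G)=\row(G)\le\eta^{-1}\tr|G|\prec K/\eta$. Since $H^\T$ is Hermitian, Lemmas~\ref{lem:transp} and~\ref{lem:adm} give
\begin{equation}\label{opb}
\kappa G^\T,\ \kappa(GB)^\T,\ \kappa(GY)^\T,\ \kappa(BGY)^\T\prec K^C/\eta\,.
\end{equation}
From \eqref{T2} and \eqref{rule} we get $\col(GY)=\col((GY)^\T)\prec K^C/\eta$. Since $B$ and $Y$ are bounded, it follows that
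\begin{equation}\label{sqb}
\sq(GY),\ \col(BGY),\ \row(GB)\prec K^C/\eta\,.
\end{equation}

The matrix $[B,h(Y)]$ has entries $[B_{ab},h(Y)]$. By \eqref{comm},
$$[B,h(Y)]^\T=\kappa\ell^{-2}\big(G^\T(BGY)^\T-(GB)^\T(GY)^\T\big)\,.$$
To bound $\col$ of each product, use \eqref{opb} for its left factor and \eqref{sqb} for its right factor. To bound $\row$, do the opposite. This gives $\sq([B,h(Y)])\prec K^C\ell^{-4}\eta^{-3}$.

We have $h(B)=1+zm-h(A)$. By \eqref{SD}, $\cD(Y)$ is therefore a polynomial in $\Theta^{-1}$, $h(1)$, $h(A)$, $h(Y)$ and $h(AY)$ with bounded coefficients. The Leibniz rule, together with $[B,\Theta^{-1}]=\Theta^{-1}[B,m]\Theta^{-1}$, yields
\begin{equation}\label{grad}
\sq([B,\cD(Y)])\prec K^C\ell^{-4}\eta^{-3}\,.
\end{equation}

We finish with a recursive moment estimate in the spirit of \cite{LS,BES3}. Let $S$ be the real or the imaginary part of $\cD(Y)$. Then $S=\tr[B,M]$, where $M$ is a linear combination of $GY$ and $(GY)^*$. By cyclicity,
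$$\av{S^{2p}}=-\av{M\,[B,S^{2p-1}]}\,.$$
Choose an eigenbasis of $S$ in $V$, with eigenvalues $s_u$. The $(u,v)$ entry of $[B_{ab},S^{2p-1}]$ is that of $[B_{ab},S]$ times a difference quotient, whose modulus is at most $p(s_u^{2p-2}+s_v^{2p-2})$. The Cauchy--Schwarz inequality in $(a,b,u,v)$ gives
$$\av{S^{2p}}\le p\,\av{S^{2p-2}\sq(M)}^{1/2}\av{S^{2p-2}\sq([B,S])}^{1/2}\,.$$
By H\"older's inequality, $\|S\|_{2p}^4\le p^2\|\sq(M)\|_p\,\|\sq([B,S])\|_p$. Now \eqref{sqb} and \eqref{grad} give $S\prec K^C/(\ell\eta)$. Since $\Theta\prec K$, the claim follows.
\end{proof}

\subsection{Continuity argument}
We prove a stronger form of Theorem~\ref{thm:local}.

\begin{proposition}\label{prop:local}
Let $\Psi=(\ell\eta)^{-1}$. Uniformly on $\mathcal S_\I(\ell^{-1+\gamma},\eM)$, and for admissible $Y$,
\begin{align}
m-m_0\prec\Psi\,,\qquad h(B)-(z-\omega_\alpha)m_0&\prec\Psi\,,\qquad h(Y)-\tr(G_\alpha Y)\prec\Psi\,,\label{LL1}\\
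\tr(BGY)-(z-\omega_\alpha)\tr(G_\alpha Y)&\prec\Psi\,,\label{LL2}\\
\av{GY}-\tr(G_\alpha Y)&\prec\Psi^2\,.\label{LL3}
\end{align}
The same bounds hold at $\bar z$, with $\omega_\alpha(\bar z)=\overline{\omega_\alpha(z)}$.
\end{proposition}

\begin{proof}
We may enlarge $\eM$. Put
$$\delta=m-m_0\,,\qquad X_\alpha=h(B)+(\omega_\alpha-z)m\,,\qquad e_\alpha=h(G_\alpha)-m_\alpha'\,.$$
Quantities with the index $\beta$ are defined by exchanging the two factors. From $h(A)+h(B)=1+zm$ and \eqref{sub},
\begin{equation}\label{XX}
X_\alpha+X_\beta=-\delta/m_0\,.
\end{equation}
Equation \eqref{SD} becomes
\begin{equation}\label{SD2}
\cR_\alpha(Y)=X_\alpha h(Y)+m\big(h((A-\omega_\alpha)Y)-\tr Y\big)\,.
\end{equation}
Taking $Y=G_\alpha$ and $Y=G_\alpha^2$, we get
\begin{equation}\label{two}
X_\alpha h(G_\alpha)+m\delta=\cR_\alpha(G_\alpha)\,,\qquad m\,e_\alpha=\cR_\alpha(G_\alpha^2)-X_\alpha h(G_\alpha^2)\,.
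\end{equation}
Let $\cE_\alpha=\cR_\alpha(G_\alpha)-X_\alpha e_\alpha-\delta^2$. The first equation, its $\beta$ version and \eqref{XX} give
\begin{equation}\label{lin}
m_\alpha'X_\alpha+m_0\delta=\cE_\alpha\,,\qquad
m_0\Big(m_\alpha'+m_\beta'-\frac{m_\alpha'm_\beta'}{m_0^2}\Big)\delta=m_\beta'\cE_\alpha+m_\alpha'\cE_\beta\,.
\end{equation}

\smallskip
\emph{Step 1. Large $z$.} Let $\mathcal C$ be the union of the two segments
$$\{\eta=\eM,\ |E|\le\eM\}\qquad\text{and}\qquad\{E=\eM,\ \ell^{-1+\gamma}\le\eta\le\eM\}\,.$$
The functions $\omega_\alpha-z$ and $\omega_\beta-z$ have non-negative imaginary parts, and their sum is $-1/m_0-z$. Their Nevanlinna measures are therefore dominated by that of $-1/m_0-z$, which has bounded mass and is supported in $[-2C_0,2C_0]$. Their limits at $\ii\infty$ are $-\tr B$ and $-\tr A$. Hence $\omega_\alpha,\omega_\beta=z+O(1)$ on $\mathcal C$, for $\eM$ large.

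Each of $G,G_\alpha,G_\beta,m,m_0$ is thus equal to $-z^{-1}(1+O(1/\eM))$ in operator norm. In particular $|\Theta|\ge1/(2|z|)$, and Proposition~\ref{prop:conc} applies with $K=1$. Moreover, $h(G_\alpha)$ and $h(G_\beta)$ equal $z^{-2}(1+O(1/\eM))$ and are invertible. From \eqref{XX} and \eqref{two},
$$\delta\,\big[m\,h(G_\alpha)^{-1}+m\,h(G_\beta)^{-1}-m_0^{-1}\big]=\cR_\alpha(G_\alpha)h(G_\alpha)^{-1}+\cR_\beta(G_\beta)h(G_\beta)^{-1}\,.$$
The bracket equals $-z(1+O(1/\eM))$. We conclude that
\begin{equation}\label{large}
\delta,\ X_\alpha\prec\Psi\qquad\text{on }\mathcal C\,.
\end{equation}
This step used only that $\mu_\alpha$ and $\mu_\beta$ have bounded support.

\smallskip
\emph{Step 2. Rough bounds on a smaller scale.} Fix $E\in\I$, and let $\varepsilon>0$ be small in terms of $\gamma$. Suppose that $\delta,X_\alpha\prec\Psi$ for $\eta\in[\eta_0,\eM]$. Step 1 gives this for $\eta_0=\eM$. We shall extend it to $\eta\ge\eta_1=\max\{\ell^{-\varepsilon}\eta_0,\ell^{-1+\gamma}\}$; finitely many such extensions cover the whole domain.

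For $\eta\ge\eta_0$ we have $m\prec1$ and $\Theta^{-1}\prec1$, by \eqref{stab2}. A dyadic decomposition gives
$$\tr|G(E+\ii\eta)|\lesssim1+\sum_{j\ge0:\ 2^j\eta\le\eM}\im m(E+\ii2^j\eta)\prec1\,.$$
When $\eta$ decreases from $\eta_0$, both $\tr|G|$ and $|\Theta^{-1}|$ grow by at most the factor $\eta_0/\eta$. For $\Theta^{-1}$ this follows from the Schwarz--Pick lemma, since $\Theta^{-1}$ maps $\C^+$ to itself. So Proposition~\ref{prop:conc} applies on $[\eta_1,\eM]$ with $K=\ell^\varepsilon$. Put $\theta=\ell^{-\gamma/4}$. For small $\varepsilon$, the four residuals
$$\cR_\alpha(G_\alpha)\,,\quad\cR_\alpha(G_\alpha^2)\,,\quad\cR_\beta(G_\beta)\,,\quad\cR_\beta(G_\beta^2)$$
are $\prec\ell^{-3\gamma/4}=\theta^3$, and $K^2\theta=o(1)$.

\smallskip
\emph{Step 3. Continuity of ranks.} All operators in \eqref{XX}--\eqref{lin} preserve $V^{(\nu)}$, and $\delta$ is a scalar there. Let $d_\nu=\dim V^{(\nu)}$. We write $T\in[s,q]$ if, on $V^{(\nu)}$, $T$ is the sum of an operator of norm at most $s$ and an operator of rank at most $q$. Under addition both parameters add. A product of elements of $[s,q]$ and $[s',q']$ lies in $[ss',q+q']$.

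Take a grid $z_0=E+\ii\eM,z_1,z_2,\dots$ with spacing at most $\ell^{-5}$ and $O(\ell^5)$ points, descending to $E+\ii\eta_1$. Fix $D>10$ and put $q_0=\ell^{-D}d_\nu$. Call $\nu$ \emph{good} if the following hold:
\begin{itemize}
\item at every grid point, $\tr|G|\le K^2$ and the four residuals lie in $[\theta^2,q_0]$;
\item at $z_0$, we have $|\delta|\le\theta$ and $X_\alpha\in[\theta,q_0]$.
\end{itemize}
By Steps 1 and 2 and Markov's inequality, $\nu$ is good with probability at least $1-\ell^{-D}$.

Let $\nu$ be good and $q\le d_\nu/10$. We claim that, at every grid point,
\begin{equation}\label{claim}
|\delta|\le\theta,\ \ X_\alpha\in[\theta,q]\qquad\Longrightarrow\qquad|\delta|\le CK^2\theta^2,\ \ X_\alpha\in[CK^2\theta^2,q+2q_0]\,.
\end{equation}
Indeed, $|m|\ge c$, and $X_\beta\in[C\theta,q]$ by \eqref{XX}. The second equation of \eqref{two} gives $e_\alpha,e_\beta\in[CK^2\theta,q+q_0]$. Hence $\cE_\alpha,\cE_\beta\in[CK^2\theta^2,2q+2q_0]$. By \eqref{lin} and \eqref{stab}, the scalar $\delta$ lies in $[CK^2\theta^2,4q+4q_0]$. Since $4q+4q_0<d_\nu$, this forces $|\delta|\le CK^2\theta^2$.

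Suppose next that $|m_\alpha'|\ge c$. Then $h(G_\alpha)=m_\alpha'+e_\alpha=T+T'$, where $\|T^{-1}\|\le C$ and $T'$ has rank at most $q+q_0$. By \eqref{two},
$$X_\alpha=\big(\cR_\alpha(G_\alpha)-m\delta-X_\alpha T'\big)T^{-1}\in[CK^2\theta^2,q+2q_0]\,.$$
Otherwise $|m_\beta'|\ge c$ by \eqref{stab2}. We then apply the same argument to $X_\beta$ and return to $X_\alpha$ through \eqref{XX}. This proves \eqref{claim}.

Between consecutive grid points, $\delta$ and $X_\alpha$ change by $O(\ell^{-3})$ in norm. The hypothesis of \eqref{claim} therefore holds at the next point, with $q+2q_0$ in place of $q$. The loss of rank is additive, so $q$ never exceeds $C\ell^{5-D}d_\nu$. Since $D$ is arbitrary, $\delta,X_\alpha\prec\theta$ on $[\eta_1,\eM]$.

\smallskip
\emph{Step 4. The optimal bound.} As in Step 2, the bound on $\delta$ allows us to take $K=1$ on $[\eta_1,\eM]$. All residuals are then $\prec\Psi$, and $m^{-1}\prec1$. If $\delta,X_\alpha\prec\vartheta\le1$, then \eqref{two} gives $e_\alpha,e_\beta\prec\vartheta+\Psi$. By \eqref{lin} and \eqref{XX}, we get $\delta,X_\alpha\prec\vartheta^2+\Psi$. Iterating finitely many times from $\vartheta=\theta$ gives $\delta,X_\alpha\prec\Psi$, which closes the induction.

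Replacing $Y$ by $G_\alpha Y$ in \eqref{SD2} gives
\begin{equation}\label{hY}
m\big(h(Y)-\tr(G_\alpha Y)\big)=\cR_\alpha(G_\alpha Y)-X_\alpha h(G_\alpha Y)\,.
\end{equation}
This proves \eqref{LL1}. Taking adjoints gives \eqref{LL1} at $\bar z$. At either point, \eqref{LL2} follows from \eqref{LL1} and Lemma~\ref{lem:SD}.

Finally, $\av{\cD(Y)}=0$ implies $\av{\cR_\alpha(Y)}=-\av{\delta\,\cD(Y)}\prec\Psi^2$. Hence $\av{\cE_\alpha},\av{\cE_\beta}\prec\Psi^2$, and \eqref{lin} and \eqref{XX} give $\av\delta,\av{X_\alpha}\prec\Psi^2$. Taking the trace of \eqref{hY} and using \eqref{LL1} gives \eqref{LL3}.
\end{proof}

Theorem~\ref{thm:local} follows from \eqref{LL1}, a union bound over a grid, and the Lipschitz continuity of $m$ and $m_0$.

\begin{proof}[Proof of Corollary~\ref{cor:rig}]
By \eqref{logTheta}, $s=-\log(\Theta/\kappa)$ is the Stieltjes transform of $\mathbf 1_{\mathcal U/\ell}(t)\,\dd t$. The function $s_0=-\log(\Theta_0/\kappa)$ has imaginary part in $(0,\pi)$ and behaves like $-1/(\kappa z)$ at infinity, so it is the Stieltjes transform of $\varrho(t)\,\dd t$. Both densities are at most $1$, have mass $1/\kappa$, and vanish on $[\eM,\infty)$ for large $\eM$. The difference of their integrals over $[E,\infty)$ is $\pi^{-1}\im\int(s-s_0)\,\dd z$, taken along the polygon through $E$, $E+\ii\eM$, $\eM+\ii\eM$, $\eM$.

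Where $\eta\le\ell^{-1+\gamma}$, the integrand is $O(\log(\ell/\eta))$. On the rest of the path, Theorem~\ref{thm:local} and \eqref{large} bound it by $\ell^\gamma/(\ell\eta)$, simultaneously for all $E\in\I$, with probability at least $1-\ell^{-D}$. The integral is therefore $O(\ell^{-1+\gamma}\log\ell)$. Take $\gamma<\epsilon$.
\end{proof}

\section{Detailed balance}\label{s:db}

Fix $x_0\in\ell\I\cap\Z$ and $E=x_0/\ell$; all bounds will be uniform in $x_0$. We apply Proposition~\ref{prop:local} on a slightly larger interval. By \eqref{stab2}, we may assume that $|m_\alpha'|\ge c$ at $E$, after exchanging $\alpha$ and $\beta$ if necessary.

For $u=\ell^\gamma$ and $z=(y+\ii u)/\ell$, we have $w_y^+\le u\im m(z)$ and $w_y^-\le u\im\Theta(z)^{-1}$. Since $\gamma$ is arbitrary,
\begin{equation}\label{wb}
w_y^\pm\prec1\qquad\text{for }|y-x_0|\le\ell^{1/2}\,.
\end{equation}

\subsection{Observables on nearby eigenspaces}
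For a function $Y$ of $A$, put
$$\varphi(Y)=\frac{\tr(|G_\alpha(E)|^2Y)}{\tr|G_\alpha(E)|^2}\,.$$
If $Y$ is Hermitian and $\varphi(Y)=0$, then $\tr(G_\alpha(E)Y)$ is real. Let
$$J_\eta=\mathbf 1(|H-E|\le\eta)\,,\qquad S_Y(\eta)=\ell\,\av{J_\eta YJ_\eta Y}\,.$$

The next lemma is an analogue of eigenstate thermalization \cite{CES}. The idea of estimating a two-resolvent trace in expectation on a scale below $\ell^{-1/2}$ is also used in \cite{GHW}.

\begin{lemma}\label{lem:QUE}
If $Y$ is Hermitian and admissible, and $\varphi(Y)=0$, then $S_Y(\ell^{-3/5})\le\ell^{-1/25}$ for large $\ell$.
\end{lemma}

\begin{proof}
Let $z=E+\ii\eta$ with $\ell^{-3/5}\le\eta\le\ell^{-1/2}$, and let $z'\in\{z,\bar z\}$. Put
$$G'=G(z')\,,\qquad G_\alpha'=G_\alpha(z')\,,\qquad Q=GYG'\,.$$
For admissible $T$, expand $\av{[B,QT]}=0$ entrywise. The commutator acts only on $G$ and $G'$, and \eqref{comm} gives
$$\big\langle m\tr(BQT)-h(B)\tr(QT)+\tr(Q)\tr(BG'T)-\tr(QB)\tr(G'T)\big\rangle=0\,.$$
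In each term, we replace the factor that does not contain $Q$ by its deterministic value from Proposition~\ref{prop:local}. The error is $O(\Delta)$, where
$$\Delta=1+\ell^\epsilon\frac{\|Q\|_1}{\ell\eta}$$
and $\epsilon>0$ is arbitrary. With $t=\av{Q(B-z'+\omega_\alpha(z'))}$, the result is
$$m_0\av{(B-z+\omega_\alpha(z))QT}=\tr(G_\alpha'T)\,t+O(\Delta)\,.$$
Now $(B-z+\omega_\alpha(z))Q=YG'-G_\alpha^{-1}Q$. Take $T=T_1G_\alpha$ with $T_1\in\{1,Y\}$, and note that $\av{YG'T}=O(1)$ by \eqref{LL3}. We obtain
\begin{equation}\label{tworesolvent}
\av{QT_1}=-m_0^{-1}\tr(G_\alpha G_\alpha'T_1)\,t+O(\Delta)\,.
\end{equation}
We also have $\|Q\|_1\lesssim\|G\|_2^2=\eta^{-1}\E\im m\lesssim\eta^{-1}$.

If $z'=\bar z$, then $\tr(G_\alpha G_\alpha'Y)=O(\eta)$, because $\varphi(Y)=0$ and $\omega_\alpha$ is Lipschitz. Since $|t|\lesssim\eta^{-1}$, we get $\av{QY}=O(\Delta)$.

If $z'=z$, then $\av Q=\partial_z\av{GY}$. Cauchy's estimate and \eqref{LL3} bound this by $C+\ell^{-2+\epsilon}\eta^{-3}\lesssim1$. Since $|\tr G_\alpha^2|=|m_\alpha'|\ge c$, the case $T_1=1$ of \eqref{tworesolvent} gives $t=O(\Delta)$. So $\av{QY}=O(\Delta)$ here too.

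The trace $\av{(\im G)Y(\im G)Y}$ is a linear combination of these two traces and their conjugates. Using $J_\eta\le2\eta\im G$, we arrive at
\begin{equation}\label{Sb}
S_Y(\eta)\lesssim\ell\eta^2+\ell^\epsilon\eta\max_{z'}\|Q\|_1\,.
\end{equation}
At $\eta_1=\ell^{-1/2}$ this gives $S_Y(\eta_1)\lesssim\ell^\epsilon$.

Now take $\eta=\ell^{-3/5}$ and write
$$Q=GJ_{\eta_1}YJ_{\eta_1}G'+G(1-J_{\eta_1})YG'+GJ_{\eta_1}Y(1-J_{\eta_1})G'\,.$$
We have $\|G(1-J_{\eta_1})\|_2^2\le2\|G(E+\ii\eta_1)\|_2^2\lesssim\eta_1^{-1}$, and likewise for $G'$. H\"older's inequality then gives
$$\eta\|Q\|_1\lesssim\Big(\frac{S_Y(\eta_1)}{\ell\eta}\Big)^{1/2}+\Big(\frac\eta{\eta_1}\Big)^{1/2}\lesssim\ell^{-1/20}\,.$$
Inserting this into \eqref{Sb} proves the lemma.
\end{proof}

\subsection{The balance relation}
Let $R\le\ell^{1/5}$ be a positive integer, and put
$$\Lambda=\{y\in\Z:\ |y-x_0|\le2R\}\,,\qquad r=|\Theta_0(E)|\,.$$
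Given $x,x+1\in\Lambda$, a \emph{movable} configuration is a set $\xi\subset\Lambda$ with $x\in\xi$ and $x+1\notin\xi$. We write $\xi^+$ for the set obtained by moving the particle at $x$ to $x+1$.

\begin{proposition}\label{prop:db}
For $x,x+1\in\Lambda$,
$$\sum_{\xi\ \mathrm{movable}}\Big|r^{-1}\E\big[w_x^+;\,\X\cap\Lambda=\xi\big]-r\,\E\big[w_x^-;\,\X\cap\Lambda=\xi^+\big]\Big|\lesssim\ell^{-1/60}\,.$$
\end{proposition}

\begin{proof}
Let $\Phi$ be a real function with $|\Phi|\le1$, supported on movable configurations. Define $\Phi^+(\xi^+)=\Phi(\xi)$, and let $\Phi^+$ vanish on all other configurations. We evaluate both at $\X\cap\Lambda$. It suffices to prove, uniformly in $\Phi$, that
\begin{equation}\label{dbgoal}
\E[\Phi w_x^+]=r^2\,\E[\Phi^+w_x^-]+O(\ell^{-1/60})\,.
\end{equation}

Put
$$\Ac=A-\varphi(A)\,,\qquad \sigma=\varphi(\Ac^2)\,,\qquad Y_2=\Ac^2-\sigma\,.$$
The density of $\varphi$ with respect to $\mu_\alpha$ is bounded below, and $\mu_1$ is not a point mass. Hence $\sigma\ge c$. Lemma~\ref{lem:QUE} applies to $\Ac$ and $Y_2$. Let $\mathcal W=\{y:|y-x_0|\le\ell^{2/5}\}$, and let $J=J_{\ell^{-3/5}}=\sum_{y\in\mathcal W}\Pi_y$.

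\smallskip
\emph{Step 1. Exchanging two jumps.} Since $\Ac$ is invariant, Lemma~\ref{lem:basic}$(i)$ shows that $P_\nu\Pi_x\Ac\Pi_yP_{\nu'}$ can be non-zero only if the jump $x\to x+1$ in $\X(\nu)$ and the jump $y\to y+1$ in $\X(\nu')$ lead to the same configuration. For $y\notin\mathcal W$ the second jump does not affect $\Lambda$. Therefore
$$\Phi\,\Pi_x\Ac(1-J)=\Pi_x\Ac(1-J)\,\Phi^+\,.$$
Multiply by $\ell\Ac$ on the right and take the trace. The two terms containing $J$ are each bounded by $S_{\Ac}(\ell^{-3/5})$. So
\begin{equation}\label{flux}
\ell\av{\Phi\Pi_x\Ac^2}=\big\langle\Phi^+\,\ell\tr(\Ac\Pi_x\Ac)\big\rangle+O(\ell^{-1/25})\,.
\end{equation}
The left side is $\sigma\E[\Phi w_x^+]+\ell\av{\Phi\Pi_xJY_2J}$. By the Cauchy--Schwarz inequality, \eqref{wb} and Lemma~\ref{lem:QUE},
\begin{equation}\label{left}
\ell\av{\Phi\Pi_x\Ac^2}=\sigma\E[\Phi w_x^+]+O(\ell^{-1/60})\,.
\end{equation}

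\smallskip
\emph{Step 2. A residue.} We work on the components $V^{(\nu)}$ with $x\notin\X$ and $x+1\in\X$, which carry $\Phi^+$. On these components $\Pi_x=0$, so $h(M)$ is regular at $z=x/\ell$. By \eqref{Theta}, $\Theta^{-1}$ has a pole at this point, and $m(x/\ell)=\kappa$.

We have $\cD(\Ac)=\tr(\Ac G\Ac)-h(\Ac^2)$. Substituting $h(B)=1+zm-h(A)$ in \eqref{SD} gives
$$\Theta\,\cD(\Ac)=h(\Ac)-h(\Ac)^2+m\,h(Y_2)+\sigma m^2-m\tr\Ac\,.$$
Comparing the residues of $\cD(\Ac)$ at $x/\ell$ in these two expressions, we find
\begin{equation}\label{residue}
\ell\tr(\Ac\Pi_x\Ac)=w_x^-\Big[h(\Ac)-h(\Ac)^2+\kappa h(Y_2)+\sigma\kappa^2-\kappa\tr\Ac\Big]_{z=x/\ell}\,.
\end{equation}

\smallskip
\emph{Step 3. Values on the real axis.} For $Y\in\{\Ac,Y_2\}$ we claim that
\begin{equation}\label{realaxis}
\big\|\mathbf 1(x\notin\X)\big(h(Y)|_{z=x/\ell}-\tr(G_\alpha(E)Y)\big)\big\|_2\prec\ell^{-1/50}\,.
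\end{equation}
Let $u=\ell^{1/5}$ and $z_1=(x+\ii u)/\ell$. By \eqref{LL1}, $h(Y)|_{z_1}-\tr(G_\alpha(E)Y)\prec\ell^{-1/5}$. When $x\notin\X$,
$$h(Y)|_{x/\ell}-h(Y)|_{z_1}=\ell\sum_{y\ne x}k_y\tr(\Pi_yY)\,,\qquad |k_y|\le\min\Big\{\frac2{|y-x|},\frac u{|y-x|^2}\Big\}\,,$$
where $k_y=(y-x)^{-1}-(y-x-\ii u)^{-1}$. By Lemma~\ref{lem:basic}$(ii)$, the terms with $y\notin\mathcal W$ have total norm at most
$$C\sum_{y\notin\mathcal W}|k_y|w_y^+\lesssim u\,\ell^{-2/5}\im m(E+\ii\ell^{-3/5})\prec\ell^{-1/5}\,.$$
In the terms with $y\in\mathcal W$ we may replace $Y$ by $JYJ$. By \eqref{CS} and \eqref{wb}, the squared $2$-norm of their sum is at most
$$\Big\langle\Big(\sum_{y\in\mathcal W\setminus\{x\}}|k_y|^2w_y^+\Big)\,\ell\col(JYJ)\Big\rangle\prec\ell^{-1/25}\,,$$
where we used Lemma~\ref{lem:QUE}. This proves \eqref{realaxis}.

\smallskip
\emph{Step 4. The constant.} The numbers $b_1=\tr(G_\alpha(E)\Ac)$ and $b_2=\tr(G_\alpha(E)Y_2)$ are real. Consider the real quadratic polynomial
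$$\mathfrak q(t)=\sigma t^2+(b_2-\tr\Ac)\,t+b_1-b_1^2\,.$$
By \eqref{residue}, \eqref{realaxis} and \eqref{wb}, the right side of \eqref{flux} equals $\mathfrak q(\kappa)\,\E[\Phi^+w_x^-]+O(\ell^{-1/60})$.

Put $\omega=\omega_\alpha(E)-\varphi(A)$ and $m_0=m_0(E)$, so that $G_\alpha(E)=(\Ac-\omega)^{-1}$. Then
$$b_1=1+\omega m_0\,,\qquad b_2+\sigma m_0=\tr\Ac+\omega b_1\,.$$
These give $\mathfrak q(m_0)=0$. As $m_0$ is not real, $\mathfrak q(\kappa)=\sigma|\kappa-m_0|^2=\sigma r^2$. Together with \eqref{flux} and \eqref{left}, this proves \eqref{dbgoal}.
\end{proof}

\section{Proof of Theorem~\ref{thm:sine}}\label{s:sine}

We keep the notation of Section~\ref{s:db}, and choose
$$L=\ell^{1/100}\,,\qquad R=\lceil L^3\rceil\,.$$
Write $\Theta_0(E)=r\,e^{-\ii\pi\varrho}$, where $\varrho=\varrho(E)$. Let $\Omega$ be the event that \eqref{locallaw} holds on the enlarged interval, with $\gamma=1/200$ and $\epsilon=1/1000$. Its complement has probability $O(\ell^{-D})$ for every $D$.

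\subsection{The fermionic state}
Let $p(\xi)=\P(\X\cap\Lambda=\xi)$. The exterior algebra of $\C^\Lambda$ has the orthonormal basis $e_\xi=e_{y_1}\wedge\dots\wedge e_{y_j}$, where $\xi=\{y_1<\dots<y_j\}$. Let $\psi_x^*$ be exterior multiplication by $e_x$, and let $\psi_x$ be its adjoint. These operators satisfy the canonical anticommutation relations. Moreover, $\psi_x^*\psi_xe_\xi=\mathbf 1(x\in\xi)e_\xi$, and $\psi_{x+1}^*\psi_xe_\xi=e_{\xi^+}$ for movable $\xi$.

Define the unit vector $\mathbf v$ and the matrix $\Gamma$ by
$$\mathbf v=\sum_\xi\sqrt{p(\xi)}\,e_\xi\,,\qquad \Gamma(x,y)=(\mathbf v,\psi_y^*\psi_x\mathbf v)\,,$$
and extend $\Gamma$ by zero to $l^2(\Z)$. It is real and symmetric, and the anticommutation relations give $0\le\Gamma\le1$. We have
$$\Gamma(x,x)=\P(x\in\X)\,,\qquad \Gamma(x,x+1)=\sum_{\xi\ \mathrm{movable}}\sqrt{p(\xi)p(\xi^+)}\,.$$

\begin{lemma}\label{lem:hop}
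For $|x-x_0|\le R$,
$$2\Gamma(x,x+1)\ge r^{-1}\E w_x^++r\,\E w_x^--C\ell^{-0.014}\,.$$
\end{lemma}

\begin{proof}
Let $\xi$ be movable, and let $\nu,\nu'\in\Omega$ satisfy $\X(\nu)\cap\Lambda=\xi$ and $\X(\nu')\cap\Lambda=\xi^+$. Put
$$O_\nu(u)=\prod_{y\in\X(\nu)\setminus\Lambda}\frac{u+1-y}{u-y}\,.$$
By \eqref{weights}, $w_x^+(\nu)w_x^-(\nu')=O_\nu(x)/O_{\nu'}(x)$.

Let $s=L^{3/2}$. On the segment from $x$ to $x+\ii s$, the logarithmic derivatives of $O_\nu$ and $O_{\nu'}$ are $O(1/R)$. At $z=(x+\ii s)/\ell$, the local law shows that the values of $\Theta$ for $\nu$ and $\nu'$ have ratio $1+O(\ell^\epsilon/s)$. The factors in \eqref{Theta} with $y\in\Lambda$ contribute $1+s^{-2}$ to this ratio. Hence
$$w_x^+(\nu)w_x^-(\nu')=1+O(s/R+\ell^\epsilon/s)=1+O(\ell^{-0.014})\,.$$

Define
$$a_\xi=r^{-1}\E[w_x^+\mathbf 1_\Omega;\,\X\cap\Lambda=\xi]\,,\qquad b_\xi=r\,\E[w_x^-\mathbf 1_\Omega;\,\X\cap\Lambda=\xi^+]\,.$$
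We have just shown that $a_\xi b_\xi\le(1+C\ell^{-0.014})\,p(\xi)p(\xi^+)$. Sum the inequality $2\sqrt{a_\xi b_\xi}\ge a_\xi+b_\xi-|a_\xi-b_\xi|$ over $\xi$. The claim follows from Proposition~\ref{prop:db} and the bound $\Gamma(x,x+1)\le1$.
\end{proof}

\subsection{The energy estimate}
Let $\mathsf h$ be the operator on $l^2(\Z)$ given by
$$(\mathsf hu)_x=2\cos(\pi\varrho)\,u_x-u_{x+1}-u_{x-1}\,.$$
Its Fourier symbol is $2\cos(\pi\varrho)-2\cos t$, which is negative exactly for $|t|<\pi\varrho$. Thus $\mathsf K_\varrho$ is the projection onto its negative spectral subspace. Write $\mathsf h=\mathsf h_+-\mathsf h_-$ for the decomposition into positive and negative parts.

Let
$$f(t)=\frac{L^2}{(t-x_0)^2+L^2}\,,\qquad g_x=\mathbf 1(|x-x_0|\le R)\,f(x-\tfrac12)^{1/2}\,,$$
and regard $g$ as a multiplication operator.

\begin{lemma}\label{lem:energy}
As $\ell\to\infty$,
\begin{equation}\label{excess}
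\Tr(g\mathsf h_+g\,\Gamma)+\Tr\big(g\mathsf h_-g\,(1-\Gamma)\big)\longrightarrow0\,.
\end{equation}
\end{lemma}

\begin{proof}
Both terms are non-negative, and their sum is $\Tr(g\mathsf hg\,\Gamma)+\Tr(g\mathsf h_-g)$. We bound this sum from above.

We have $|f''|\lesssim L^{-2}f$ and $|(\log f)''|\lesssim L^{-2}$. So, on the support of $g$,
$$g_x^2=(1+O(L^{-2}))\int_{x-1}^xf\,,\qquad g_xg_{x+1}=(1+O(L^{-2}))f(x)\,.$$
In particular $\sum_xg_x^2=\pi L+O(1/L)$. Integrating the symbol of $\mathsf h_-$ gives
\begin{equation}\label{ground}
\Tr(g\mathsf h_-g)=2L\big(\sin\pi\varrho-\pi\varrho\cos\pi\varrho\big)+o(1)\,.
\end{equation}

Next,
$$\Tr(g\mathsf hg\,\Gamma)=2\cos(\pi\varrho)\sum_xg_x^2\,\P(x\in\X)-2\sum_xg_xg_{x+1}\Gamma(x,x+1)\,.$$
We apply Lemma~\ref{lem:hop}; the total error is $O(L\ell^{-0.014})=o(1)$. The cutoff at $R$ can then be removed. Indeed, by the local law at $z_R=(x_0+\ii R)/\ell$,
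$$\sum_{|x-x_0|\ge R}f(x)\,\E(w_x^++w_x^-)\le\frac{2L^2}R\,\E\im\big(m(z_R)+\Theta(z_R)^{-1}\big)\lesssim\frac1L\,,$$
and the tail of $\int f$ is $O(1/L)$ as well. We obtain
\begin{equation}\label{energy}
\Tr(g\mathsf hg\,\Gamma)\le\E\Big[2\cos(\pi\varrho)\int_{\mathcal U}f-\sum_xf(x)\big(r^{-1}w_x^++r\,w_x^-\big)\Big]+o(1)\,.
\end{equation}

Let $z=(x_0+\ii L)/\ell$. By \eqref{Theta} and \eqref{logTheta},
$$\sum_xf(x)w_x^+=-L\im\Theta(z)\,,\qquad \sum_xf(x)w_x^-=L\im\frac1{\Theta(z)}\,,\qquad \int_{\mathcal U}f=-L\im\log\Theta(z)\,.$$
The bracket in \eqref{energy} therefore equals $L\im F(v)$, where
$$v=\log\frac{\Theta(z)}r\,,\qquad F(v)=2\sinh v-2v\cos\pi\varrho\,.$$
On $\Omega$ we have $v=-\ii\pi\varrho+O(\ell^\epsilon/L)$. The decisive point is that $F'(-\ii\pi\varrho)=0$, so the error enters only quadratically. On $\Omega$,
$$L\im F(v)=-2L\big(\sin\pi\varrho-\pi\varrho\cos\pi\varrho\big)+O(\ell^{2\epsilon}/L)\,.$$
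Off $\Omega$ the bracket is polynomially bounded. Adding \eqref{ground} proves the lemma.
\end{proof}

\subsection{Identification of the limit}

\begin{proof}[Proof of Theorem~\ref{thm:sine}]
Take any sequence $x_0\in\ell\I\cap\Z$, and translate $x_0$ to the origin. The vectors $\mathbf v$ define states on the anticommutation algebras of intervals that exhaust $\Z$. Along a subsequence, $\varrho\to\rho\in(0,1)$ and these states converge to a state $\phi$ on the anticommutation algebra of $l^2(\Z)$. The matrices $\Gamma$ then converge weakly to the two-point function $\Gamma_\infty$ of $\phi$. It suffices to show that $\phi$ has the correlation functions of $\mathsf K_\rho$.

For a unit vector $u\in l^2(\Z)$, Lemma~\ref{lem:energy} gives
$$\big(g\mathsf h_+^{1/2}u,\,\Gamma g\mathsf h_+^{1/2}u\big)\le\Tr(g\mathsf h_+g\,\Gamma)\longrightarrow0\,.$$
The same holds with $\mathsf h_-$ and $1-\Gamma$. Now $g\to1$ strongly, and $\mathsf h_\pm^{1/2}$ converge in norm to the corresponding operators for $\rho$. For these limiting operators we get
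$$\Gamma_\infty\mathsf h_+^{1/2}=0\,,\qquad (1-\Gamma_\infty)\mathsf h_-^{1/2}=0\,.$$
The ranges of $\mathsf h_+^{1/2}$ and $\mathsf h_-^{1/2}$ are dense in the kernel and in the range of $\mathsf K_\rho$, respectively. Hence $\Gamma_\infty=\mathsf K_\rho$.

We conclude with the standard fact that a state whose two-point function is a projection is quasi-free. Let $\mathbf o$ be the cyclic vector of $\phi$, and let $\psi(u)$ be the annihilation operator of $u\in l^2(\Z)$. Then
$$\|\psi(u)\mathbf o\|^2=(u,\mathsf K_\rho u)\,,\qquad \|\psi(u)^*\mathbf o\|^2=(u,(1-\mathsf K_\rho)u)\,.$$
So $\mathbf o$ is annihilated by $\psi(u)$ for $u$ in the kernel of $\mathsf K_\rho$, and by $\psi(u)^*$ for $u$ in its range. Split each $e_y$ along these two subspaces and anticommute the annihilating operators to the right. This gives Wick's formula
$$\phi\big(\psi_{y_1}^*\psi_{y_1}\cdots\psi_{y_p}^*\psi_{y_p}\big)=\det\big[\mathsf K_\rho(y_i,y_j)\big]_{i,j=1}^p\,.$$
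The left side is the limit of $\P(x_0+y_1,\dots,x_0+y_p\in\X)$.
\end{proof}

\section{Several factors and symmetric groups}\label{s:app}

\begin{proof}[Proof of Corollary~\ref{cor:many}]
First sample a component $V_\beta$ of the product of the last $j-1$ factors. Conditionally on $\beta$, the signature $\nu$ has the law \eqref{LR} with $\alpha=\alpha^{(1)}$. By Lemma~\ref{lem:basic} and the triangle inequality, $\mu_\beta$ is supported in $[-jC_0,jC_0]$.

The estimate \eqref{large} needs only bounded supports. Applying it to one factor at a time, and using the weak continuity of $\boxplus$ \cite{BV}, shows that $\mu_\beta\to\mu_2\boxplus\dots\boxplus\mu_j$ in probability. This limit has a non-zero absolutely continuous part \cite{Bel}, so its support is infinite. Theorem~\ref{thm:sine} holds along every sequence satisfying Assumption~\ref{ass}. The conditional correlation functions therefore converge in probability, and we may take their expectations.
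\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:sym}]
Take $N=n^5=\ell^{10}$, and complete all diagrams by zeros to signatures of length $N$. The support condition implies that $\alpha$ and $\beta$ have $O(\ell)$ rows and columns. The same is then true of every $\nu$ with $c^\nu_{\alpha\beta}\ne0$. The hook content formula reads
$$\dim V_\nu=\frac{f^\nu N^{|\nu|}}{|\nu|!}\prod_{\square\in\nu}\Big(1+\frac{c(\square)}N\Big)\,.$$
It has two consequences. First, $\P(\nu)/\widetilde\P(\nu)=1+O(\ell^{-7})$, uniformly in $\nu$. Second, $\dd\mu_\nu(t)=(1+\kappa t)\,\dd\widetilde\mu_\nu(t)$, and likewise for $\alpha$ and $\beta$, with $\kappa=\ell^{-9}$.

Hence $\mu_\alpha,\mu_\beta$ satisfy Assumption~\ref{ass} with the same limits. Theorem~\ref{thm:sine} now gives $(ii)$, because $\kappa\to0$ and $-\arg(-m)=\pi-\arg m$ for $m\in\C^+$.

For $(i)$, recall from \cite{BV} that the L\'evy distance between two free convolutions is at most the sum of the L\'evy distances between their factors. So $\mu_\alpha\boxplus\mu_\beta$ and $\widetilde\mu_\alpha\boxplus\widetilde\mu_\beta$ are at L\'evy distance $O(\kappa)$, as are $\mu_\nu$ and $\widetilde\mu_\nu$. Integrating by parts, the corresponding Stieltjes transforms differ by $O(\kappa\eta^{-2})=O(\ell^{-7})$. Thus $(i)$ follows from Theorem~\ref{thm:local}.
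\end{proof}

\end{document}
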